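\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bA}{\mathbf A}
\newcommand{\fG}{\mathfrak G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
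\setcounter{tocdepth}{1}

\title{A Dimension-Free Sharpened Hausdorff--Young Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Let $1<p<2$, let $q=p/(p-1)$, and normalize the Fourier transform on $\R^d$ by
\[ \widehat f(\xi)=\int_{\R^d}e^{-2\pi i x\cdot\xi}f(x)\,dx. \]
Extending the work of Babenko \cite{babenko} on even integers $q$, Beckner \cite{beckner} proved that
\begin{equation}\label{eq:HY}
\norm{\widehat f}_q\le \bA_p^d\norm f_p,\qquad \bA_p=p^{1/2p}q^{-1/2q}.
\end{equation}
Let $\fG$ be the set of Gaussians $ce^{-Q(x)+x\cdot v}$, with $c\in\bbC$, $v\in\bbC^d$, and $Q$ a real positive definite quadratic form. These give equality in \eqref{eq:HY}, and by a theorem of Lieb \cite{lieb} no other functions do. For $0\ne f\in L^p(\R^d)$ put
\[
\delta_p(f)=1-\frac{\norm{\widehat f}_q}{\bA_p^d\norm f_p},
\qquad \dist_p(f,\fG)=\inf_{G\in\fG}\norm{f-G}_p .
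\]
Christ \cite{christ} showed that for each $p$ and $d$ there is a constant $c(p,d)>0$ for which
\begin{equation}\label{eq:christ}
\delta_p(f)\ge c(p,d)\Big(\frac{\dist_p(f,\fG)}{\norm f_p}\Big)^2 .
\end{equation}
His proof rests on a compactness theorem, obtained from additive combinatorics, and supplies no lower bound for $c(p,d)$. As far as we know, \eqref{eq:christ} has remained the strongest global estimate; see \cite{bennettchrist} for a recent application.

Here we determine the order of magnitude of the best constant in \eqref{eq:christ}, simultaneously in both parameters. It is $(p-1)(2-p)$, in every dimension.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for all $d\ge1$, all $p\in(1,2)$, and all nonzero $f\in L^p(\R^d)$,
\begin{equation}\label{eq:main}
\norm{\widehat f}_q\le \bA_p^d\Big[1-c\,(p-1)(2-p)\Big(\frac{\dist_p(f,\fG)}{\norm f_p}\Big)^2\,\Big]\norm f_p .
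\end{equation}
There is no pair $(p,d)$ for which \eqref{eq:main} holds for all $f$ with a constant $c>3^6$.
\end{theorem}

The constant $c$ is effectively computable from the proof, although we have not evaluated it. Neither \eqref{eq:christ} nor Lieb's theorem is used.

\subsection{Refinements}
The deficit $\delta_p(f)$ is not comparable to any power of the distance to $\fG$; see \cite{christ}. It is comparable to the defect in H\"older's inequality when $f$ is tested against Gaussians. Define
\[
\Lambda_p(f)=\sup\Big\{\Big|\int fG\,\Big| : G\in\fG,\ \norm G_q=1\Big\},
\qquad \Gamma_p(f)=1-\frac{\Lambda_p(f)}{\norm f_p}.
\]
Uniform convexity gives (Lemma~\ref{lem:normal})
\begin{equation}\label{eq:Gammadist}
\Gamma_p(f)\ge\frac{p-1}2\Big(\frac{\dist_p(f,\fG)}{\norm f_p}\Big)^2 .
\end{equation}

\begin{theorem}\label{thm:refined}
For each $\eps\in(0,1)$ there is $\kappa\in(0,1)$, depending on $\eps$ alone, such that for all $d\ge1$, all $p\in(1,2)$, and all nonzero $f\in L^p(\R^d)$,
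\begin{equation}\label{eq:refined}
(1-\eps)\,p(2-p)\,\min\big(\Gamma_p(f),\kappa/q\big)\ \le\ \delta_p(f)\ \le\ \Gamma_p(f).
\end{equation}
The factor $p(2-p)$ is optimal for every $p$ and $d$: it is the lower limit of $\delta_p(f)/\Gamma_p(f)$ as $\Gamma_p(f)\to0^+$.
\end{theorem}

Thus for fixed $p$, the quantities $\delta_p$ and $\Gamma_p$ are comparable on all of $L^p(\R^d)\setminus\{0\}$, uniformly in $d$. Since $1/q\ge(p-1)/2$, inequalities \eqref{eq:Gammadist} and \eqref{eq:refined} yield
\begin{equation}\label{eq:refineddist}
\delta_p(f)\ge(1-\eps)\,\tfrac12\,p(p-1)(2-p)\,\min\Big(\frac{\dist_p(f,\fG)^2}{\norm f_p^2},\ \kappa\Big).
\end{equation}
The coefficient in the local estimates of \cite[Theorems 1.2 and 1.3]{christ} is $\frac12(p-1)(2-p)$ in the present normalization. The additional factor $p$ is discussed in \S\ref{sec:remark}.

\subsection{Reduction to a neighborhood of the Gaussians}
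The following statement takes the place of compactness. No constant is lost in it.

\begin{proposition}\label{prop:reduction}
Fix $d\ge1$, $p\in(1,2)$, and $\vartheta,m\in(0,1)$. Suppose that $\delta_p(F)\ge m$ for every $F$ with $\Gamma_p(F)=\vartheta$. Then $\delta_p(f)\ge m$ for every $f$ with $\Gamma_p(f)\ge\vartheta$.
\end{proposition}

The division of a stability problem into a local and a global part goes back to Bianchi and Egnell \cite{BE}. The idea of handling the global part by running a monotone flow until it enters the local regime was used by Christ \cite{christRS} for the Riesz--Sobolev inequality. Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL} combined it with a uniform local analysis to obtain optimal dimensional dependence for the Sobolev and logarithmic Sobolev inequalities, and their work is the model for ours. Ammari and Figalli \cite{AF} use Gaussian convolution in the same way for Brascamp--Lieb inequalities.

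Those flows are adapted to nonnegative functions. For the Fourier transform, the natural heat flow monotonicity fails unless $q$ is an even integer \cite{BBC}. There is, however, a monotone \emph{average} over Gaussian windows. It underlies Janson's proof of complex hypercontractivity \cite{janson} (see Ivanisvili and Volberg \cite{IV}), and appears explicitly in the recent work of Qiu and Xiong \cite{QX}. In those papers it serves to prove sharp inequalities. We read it as the statement that the deficit is a supermartingale along Eldan's stochastic localization \cite{eldan} of $|f|^p$, and we stop each path separately. A related process was applied to logarithmic Sobolev stability in \cite{ELS}.

Most of the work lies in the local analysis. It starts, as in \cite{christ}, from the Hermite expansion of the second variation and a splitting of the perturbation by size. But the Taylor remainder in \cite{christ} is of order $\min(q,3)$, which degenerates to the order of the main term as $p\to2$, and its coefficients blow up as $p\to1$. Each endpoint requires a different argument.

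\subsection{The entropic uncertainty inequality}
Let $\norm f_2=1$, and suppose that $|f|^2\log|f|$ and $|\widehat f|^2\log|\widehat f|$ are integrable. Set
\[
\cE(f)=-\int|f|^2\log|f|^2-\int|\widehat f|^2\log|\widehat f|^2-d\log(e/2).
\]
The inequality $\cE(f)\ge0$ was conjectured by Hirschman \cite{hirschman} and proved in \cite{beckner,BBM} by differentiating \eqref{eq:HY} at $p=2$. Equality holds only for Gaussians \cite{OP}. Kim \cite{kim} disproved stability in certain weighted norms, left open stability with respect to Lebesgue measure, and explained that it would be approachable if the estimates of \cite{christ} were suitably uniform as $p\to2$. Whether near equality forces $f$ to be nearly Gaussian has been asked again by Massouli\'e \cite{massoulie}. Theorem~\ref{thm:refined} has the uniformity needed to answer this.

\begin{corollary}\label{cor:entropy}
Let $\eps,\kappa$ be as in Theorem~\ref{thm:refined}. For every $d\ge1$ and every $f$ as above,
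\[ \cE(f)\ge4(1-\eps)\min\big(\dist_2(f,\fG)^2,\kappa\big). \]
In particular, $\cE(f)\ge c\,\dist_2(f,\fG)^2$ with an absolute constant $c>0$. The exponent $2$ and the factor $4$ are optimal.
\end{corollary}

\section{Outline of the proof}

\begin{enumerate}
\item The supremum defining $\Lambda_p(f)$ is attained. A symmetry moves the maximizer to a standard position. Then $f$ becomes a function $1+r$ on Gauss space, where $r$ is orthogonal to the tangent space of $\fG$, and the Fourier transform becomes a Hermite multiplier $T$.

\item Multiplication by a random, progressively narrower Gaussian deforms $f$ continuously, drives $\Gamma_p$ to zero, and decreases the deficit on average. Optional stopping gives Proposition~\ref{prop:reduction}.

\item It remains to compare $\norm{1+Tr}_q-1$ with $\norm{1+r}_p-1$ when the latter is at most a small multiple of $1/q$. To second order their ratio is at most $(p-1)^2=1-p(2-p)$.

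\item For $p$ bounded away from $2$, we dualize and estimate a bilinear form. Where $r$ is large it is nearly real and positive on average, and this compensates for the size of $q$ when $p$ is close to $1$.

\item For $p$ near $2$, all errors must be small multiples of $2-p$. Inequality \eqref{eq:HY} implies that a certain Hermitian form, with weights adapted to $r$ and $Tr$, is nonnegative. We evaluate this form on the difference between $r$ and a smoothed copy of $r$, and obtain the required gap.

\item Cubic perturbations show that the constants are sharp. Letting $p\to2$ gives the entropic inequality.
\end{enumerate}

\section{Notations}

The letters $C,c$ denote positive absolute constants, which may change from line to line. They never depend on $d$ or $p$. We write
\[ w=\sqrt{p-1},\qquad\text{so that}\qquad \frac1q\le w^2=\frac1{q-1}\le\frac2q . \]
Let $\gamma$ be the standard Gaussian probability measure on $\R^d$, and let $\E$ denote integration against $\gamma$. Norms of functions named $f,F,G,\phi$, and of their Fourier transforms, are taken with respect to Lebesgue measure. Unless otherwise indicated, other norms are taken with respect to $\gamma$.

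Let $J_n$ be the orthogonal projection of $L^2(\gamma)$ onto the span of the Hermite polynomials of degree $n$. It has finite rank, extends to $L^p(\gamma)$, and commutes with complex conjugation. The symbols $J_{\le t}$, $J_{>t}$, $J_{\ge t}$ have the evident meanings. For complex $|z|\le1$ put $U_z=\sum_nz^nJ_n$. Nelson's theorem \cite{nelson} gives
\begin{equation}\label{eq:nelson}
\norm{U_zg}_t\le\norm g_2\qquad\text{if } t\ge2\text{ and }|z|^2\le(t-1)^{-1}.
\end{equation}
Consequently, using duality for the second inequality,
\begin{equation}\label{eq:poly}
\norm{J_{\le n}g}_t\le(t-1)^{n/2}\norm g_2\quad(t\ge2),
\qquad \norm{J_{\le n}g}_2\le3^{n/2}\norm g_{4/3}.
\end{equation}

Let $\cP$ be the real vector space of complex polynomials of degree at most $2$ whose homogeneous quadratic part is real. The operator
\[ \Pi g=J_0g+J_1g+J_2\Re g \]
is the orthogonal projection onto $\cP$ for the inner product $\Re\E[g_1\overline{g_2}]$. Define
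\[ \cN=\{r\in L^p(\gamma):\Pi r=0\}. \]
This is the normal space of \cite{christ}, written in Gaussian coordinates.

\section{Generalities}

The functional $\Lambda_p$ is a norm, since $f*e^{-\pi|x|^2}\equiv0$ only if $f=0$. It satisfies $\Lambda_p(f)\le\norm f_p$, with equality on $\fG$. The quantities $\delta_p(f)$, $\Gamma_p(f)$, and $\dist_p(f,\fG)/\norm f_p$ are continuous on $L^p\setminus\{0\}$. They are invariant under multiplication by nonzero scalars, modulation, and invertible affine changes of variables. These symmetries act transitively on $\fG\setminus\{0\}$.

\begin{lemma}[Escape of Gaussians]\label{lem:escape}
Let $1<s<\infty$, and let $G_k\in\fG$ satisfy $\norm{G_k}_s=1$. Either $G_k\to0$ weakly, or along some subsequence the parameters of $G_k$ converge to those of a nonzero Gaussian. In particular, the supremum defining $\Lambda_p(f)$ is attained.
\end{lemma}

\begin{proof}
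Write $G_k=c_ke^{-Q_k(x-a_k)+ib_k\cdot x}$ with $a_k,b_k\in\R^d$. Then $|c_k|$ is a fixed multiple of $(\det Q_k)^{1/2s}$. If the second alternative fails, every subsequence has a further subsequence of one of the following types.

If the largest eigenvalue of $Q_k$ tends to infinity, then $|G_k|^s$ concentrates on slabs of vanishing width. If $Q_k$ converges to a singular form, or converges to a definite form while $|a_k|\to\infty$, then $G_k\to0$ locally uniformly. If $Q_k$ converges to a definite form, $a_k$ converges, and $|b_k|\to\infty$, then the Riemann--Lebesgue lemma applies. In each case $\int\phi G_k\to0$ for all $\phi\in C_c(\R^d)$.
\end{proof}

Following Beckner, we associate to $f\in L^p(\R^d)$ functions $u$ and $Tu$ by
\begin{equation}\label{eq:transfer}
f(x)=u(\sqrt{2\pi p}\,x)\,e^{-\pi|x|^2},\qquad
\widehat f(\xi)=(Tu)(\sqrt{2\pi q}\,\xi)\,e^{-\pi|\xi|^2}.
\end{equation}
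Then $\norm f_p=p^{-d/2p}\norm u_p$ and $\norm{\widehat f}_q=q^{-d/2q}\norm{Tu}_q$. So \eqref{eq:HY} becomes
\begin{equation}\label{eq:T}
\norm{Tu}_q\le\norm u_p .
\end{equation}
A Gaussian integral shows that $T$ maps $e_z(y)=e^{z\cdot y-z\cdot z/2}$ to $e_{-iwz}$. Hence $T=U_{-iw}$ on $L^2(\gamma)$. By density, $\E[v\,Tu]=\E[u\,Tv]$ and $\E\,Tu=\E u$ for $u,v\in L^p(\gamma)$.

The inequality of Ball, Carlen, and Lieb \cite{BCL} states that in any $L^p$ space with $1<p\le2$,
\[ \norm{g_1+g_2}_p^2+\norm{g_1-g_2}_p^2\ge2\norm{g_1}_p^2+2(p-1)\norm{g_2}_p^2 . \]
It implies that $t\mapsto\norm{1+tr}_p^2-(p-1)t^2\norm r_p^2$ is convex. If $\E r=0$, the derivative of this function vanishes at $0$. We obtain a special case of an inequality of Ricard and Xu \cite{RX}:
\begin{equation}\label{eq:convexity}
\norm{1+r}_p^2\ge1+(p-1)\norm r_p^2\qquad\text{if }\E r=0.
\end{equation}

\begin{lemma}[Normal form]\label{lem:normal}
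For each nonzero $f\in L^p(\R^d)$ there is $r\in\cN$ such that
\[
1-\Gamma_p(f)=\frac1{\norm{1+r}_p},\qquad
1-\delta_p(f)=\frac{\norm{1+Tr}_q}{\norm{1+r}_p},\qquad
\frac{\dist_p(f,\fG)}{\norm f_p}\le\frac{\norm r_p}{\norm{1+r}_p}.
\]
Moreover, $\delta_p(f)\le\Gamma_p(f)$, and \eqref{eq:Gammadist} holds.
\end{lemma}

\begin{proof}
After a symmetry, $\Lambda_p(f)$ is attained at a multiple of $G_0=e^{-\pi(p-1)|x|^2}$. For $P\in\cP$ near $0$, the function $G_P(x)=G_0(x)\exp P(\sqrt{2\pi p}\,x)$ is a Gaussian, and
\begin{equation}\label{eq:testing}
\frac{|\int fG_P|}{\norm f_p\norm{G_P}_q}=\frac{|\E[ue^P]|}{\norm u_p\norm{e^P}_q}.
\end{equation}
Taking $P=0$ shows that $\E u\ne0$. Multiply $f$ by a scalar so that $u=1+r$ with $\E r=0$. The three displayed relations of the lemma follow. Since \eqref{eq:testing} is maximal at $P=0$, differentiation gives $\Re\E[uP]=\Re\E P$ for all $P\in\cP$. This says that $r\in\cN$.

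Since $\norm{1+Tr}_q\ge|\E(1+Tr)|=1$, we have $\delta_p(f)\le\Gamma_p(f)$. Finally, by \eqref{eq:convexity},
\[
(p-1)\frac{\norm r_p^2}{\norm{1+r}_p^2}\le1-(1-\Gamma_p(f))^2\le2\Gamma_p(f).\qedhere
\]
\end{proof}

\section{Stochastic localization}

Define
\[ D(f)=\norm f_p^p-\bA_p^{-dp}\norm{\widehat f}_q^p=\big(1-(1-\delta_p(f))^p\big)\norm f_p^p\ \ge0 . \]
For $t>0$ let $\phi_t>0$ be given by $\phi_t(x)^p=(t/2\pi)^{d/2}e^{-t|x|^2/2}$, so that $\norm{\phi_t}_p=1$. Put $f^{t,y}(x)=f(x)\phi_t(x-y)$. The next lemma is contained in the monotonicity theorem of \cite{QX}. Since we take \eqref{eq:HY} as known, the product argument of \cite{beckner,lieb} gives a short proof.

\begin{lemma}[Windowing]\label{lem:window}
If $f\in L^p(\R^d)$ has compact support, then
\[ \int\norm{f^{t,y}}_p^p\,dy=\norm f_p^p,\qquad\int D(f^{t,y})\,dy\le D(f). \]
\end{lemma}

\begin{proof}
The identity is Fubini's theorem. Let $F(y,\xi)=\widehat{f^{t,y}}(\xi)$. Its Fourier transform in $y$, at frequency $\zeta$, is $\widehat f(\xi+\zeta)\widehat{\phi_t}(\zeta)$. The norm of this function in $L^q(\R^{2d})$ is $\bA_p^d\norm{\widehat f}_q$. Apply \eqref{eq:HY} in $y$, and then Minkowski's integral inequality, to obtain
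\[ \norm{\widehat f}_q\le\norm F_{L^q_\xi L^p_y}\le\norm F_{L^p_yL^q_\xi}. \]
Raising this to the power $p$ proves the inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
We may assume that $\Gamma_p(f)>\vartheta$. By continuity and homogeneity we may also assume that $f$ has compact support and $\norm f_p=1$. Let $B_t$ be standard Brownian motion in $\R^d$, with expectation $\bE$, and set
\[ f_t(x)=f(x)\exp\Big(\frac{B_t\cdot x-t|x|^2/2}p\Big),\qquad Z_t=\norm{f_t}_p^p . \]
Almost surely, $t\mapsto f_t$ is a continuous path in $L^p\setminus\{0\}$ starting at $f$.

For $t>0$ the variable $y=B_t/t$ has density $\phi_t^p$, and $f_t=f^{t,y}/\phi_t(y)$. Thus for any continuous $\Psi:L^p\to[0,\infty)$ that is positively homogeneous of degree $p$,
\begin{equation}\label{eq:average}
\bE\,\Psi(f_t)=\int\Psi(f^{t,y})\,dy .
\end{equation}
Conditionally on the path up to time $s$, the function $f_{s+t}$ is obtained from $f_s$ in the way that $f_t$ is obtained from $f$. By Lemma~\ref{lem:window}, $Z_t$ is therefore a martingale and $D(f_t)$ is a nonnegative supermartingale. Both have continuous paths.

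Let $\tau=\inf\{t:\Gamma_p(f_t)\le\vartheta\}$. If $\tau<\infty$ then $\Gamma_p(f_\tau)=\vartheta$, so $D(f_\tau)\ge m'Z_\tau$ with $m'=1-(1-m)^p$. Optional stopping at the bounded time $\tau\wedge t$ gives
\[
D(f)\ge\bE\,D(f_{\tau\wedge t})\ge m'\,\bE[Z_\tau\one_{\tau\le t}]
=m'\big(1-\bE[Z_t\one_{\tau>t}]\big).
\]
It remains to show that the last expectation tends to $0$ as $t\to\infty$.

The functional $F\mapsto\norm F_p-\Lambda_p(F)$ is $2$-Lipschitz on $L^p$, and it vanishes at the Gaussian $f(y)\phi_t(\cdot-y)$. By \eqref{eq:average} and H\"older's inequality in $y$,
\begin{align*}
\vartheta\,\bE[Z_t\one_{\tau>t}]\le\bE[Z_t\Gamma_p(f_t)]
&\le2\int\norm{f^{t,y}}_p^{p-1}\,\norm{(f-f(y))\phi_t(\cdot-y)}_p\,dy\\
&\le2\Big(\int\norm{f(\cdot+z)-f}_p^p\,\phi_t(z)^p\,dz\Big)^{1/p}.
\end{align*}
This tends to $0$ by continuity of translation in $L^p$. Hence $D(f)\ge m'$, that is, $\delta_p(f)\ge m$.
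\end{proof}

\section{The local inequality}

For $s>1$ and $z\in\bbC$ define
\[
\Phi_s(z)=\frac2s\big(|1+z|^s-1-s\Re z\big),\qquad
\cQ_s(z)=(s-1)(\Re z)^2+(\Im z)^2 .
\]
The function $\Phi_s$ is convex, and is positive except at $0$. Its quadratic Taylor polynomial is $\cQ_s$. Put $E_s(g)=\E\,\Phi_s(g)$, so that
\begin{equation}\label{eq:Enorm}
\norm{1+g}_s^s=1+\tfrac s2E_s(g)\qquad\text{if }\E g=0.
\end{equation}

\begin{proposition}[Uniform local inequality]\label{prop:local}
For each $\eps\in(0,1)$ there is $\kappa_0>0$ such that for all $d\ge1$, all $p\in(1,2)$, and all $r\in\cN$ with $qE_p(r)\le\kappa_0$,
\[ E_q(Tr)\le\big((p-1)^2+\eps(2-p)\big)E_p(r). \]
\end{proposition}

The two ranges of $p$ are treated in \S\ref{sec:away} and \S\ref{sec:near}, and the proof is completed in \S\ref{sec:conclusion}. Both ranges use the following elementary bounds.

\begin{lemma}[Pointwise bounds]\label{lem:pointwise}
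Let $z\in\bbC$.
\begin{enumerate}
\item[(a)] $\Phi_p(z)\ge(1+|z|)^{-3}\cQ_p(z)$.
\item[(b)] $\Phi_p(z)\ge(p-1)|z|^2(1+|z|)^{p-2}$ and $\Phi_q(z)\le(q-1)|z|^2(1+|z|)^{q-2}$.
\item[(c)] If $|z|\le\frac12$ and $1<s\le3$, then $|\Phi_s(z)-\cQ_s(z)|\le C|s-2|\,|z|^3$.
\item[(d)] If $|z|\ge2$, then each of $|z|^p-|z|$, $\ \frac12(p-1)|z|^p$, and $|z|-\Re z$ is at most $\Phi_p(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may assume that $z\notin(-\infty,-1]$. Taylor's formula gives
\[
\Phi_s(z)=2\int_0^1(1-t)\,|1+tz|^{s-2}\Big[(s-1)|z|^2+(2-s)\frac{(\Im z)^2}{|1+tz|^2}\Big]dt .
\]
At $t=0$ the bracket equals $\cQ_s(z)$. Since $|1+tz|\le1+|z|$, (a) and (b) follow. Under the hypotheses of (c), the bracket is $\cQ_s(z)+O(|s-2||z|^3)$ and $|1+tz|^{s-2}=1+O(|s-2||z|)$. This proves (c).

For (d), let $x=|z|\ge2$. Both $1-t$ and $(1+tx)^{p-2}$ decrease in $t$, so Chebyshev's integral inequality gives
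\[ \Phi_p(z)\ge(p-1)x^2\int_0^1(1+tx)^{p-2}\,dt=x\big((1+x)^{p-1}-1\big)\ge x^p-x . \]
Next, $x^p-x\ge(1-2^{1-p})x^p\ge\frac12(p-1)x^p$. Finally, $|1+z|\ge x+x^{-1}\Re z$, and therefore
\[ \Phi_p(z)\ge2\big(|1+z|-1-\Re z\big)\ge2(1-x^{-1})(x-\Re z)\ge x-\Re z.\qedhere \]
\end{proof}

\section{Exponents bounded away from $2$}\label{sec:away}

\begin{proposition}\label{prop:away}
Let $p_1\in(1,2)$ and $\eps\in(0,1)$. There is $\kappa_1=\kappa_1(p_1,\eps)>0$ such that for all $d\ge1$, all $p\in(1,p_1]$, and all $r\in\cN$ with $qE_p(r)\le\kappa_1$,
\[ E_q(Tr)\le\big((p-1)^2+\eps\big)E_p(r). \]
\end{proposition}

In this section we split functions as $g=g_\sharp+g_\flat$, with $g_\sharp=g\one_{|g|\le2}$. Let $0<\kappa\le\frac1{20}$, and put
\[ \mu=\kappa^{1/p}\log(1/\kappa). \]
Then $\mu\ge\kappa$, and $\mu/\sqrt\kappa\to0$ as $\kappa\to0$, uniformly for $p\in(1,p_1]$.

\begin{lemma}[The large part]\label{lem:large}
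Let $r\in L^p(\gamma)$ satisfy $qE_p(r)\le\kappa$.
\begin{enumerate}
\item[(i)] $\norm{r_\flat}_p\le C\mu$ and $\norm{r_\flat}_p-\Re\E r_\flat\le C\mu/q$.
\item[(ii)] If $\norm g_t\le t$ for all $t\in[2,q]$, then $\E|r_\flat g|\le C\mu$.
\item[(iii)] $\norm{J_{\le2}r_\flat}_2\le C\mu$ and $\norm{J_1\Im r_\flat}_2\le C\mu/\sqrt q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\norm{r_\flat}_p$. By Lemma~\ref{lem:pointwise}(d), $A^p\le2\kappa$ and $A^p-\Re\E r_\flat\le2\kappa/q$. Since $A\le(2\kappa)^{1/p}\le1/e$, we also have
\[ A-A^p\le(p-1)A\log(1/A)\le C\mu/q . \]
This proves (i).

For (ii) we may assume that $g\ge0$. Write $q=k+\theta$ with $k$ an integer and $0\le\theta<1$. Then
\[ \Big(1+\frac g{3q}\Big)^q\le(1+g^\theta)\sum_{j=0}^k\frac{g^j}{3^jj!}. \]
For $j\le k$, both $\E g^j$ and $\E g^{j+\theta}$ are at most $(j+2)^{j+1}$. The series $\sum_j(j+2)^{j+1}/(3^jj!)$ converges because $e<3$. Hence $\norm{1+g/(3q)}_q\le1+C/q$. By H\"older's inequality,
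\[ \E|r_\flat|+\frac1{3q}\E|r_\flat g|\le A\Big(1+\frac Cq\Big). \]
Since $\E|r_\flat|\ge\Re\E r_\flat$, (ii) follows from (i).

By \eqref{eq:poly}, (ii) applies to every polynomial of degree at most $2$ with unit $L^2$ norm. This gives the first bound in (iii). Let $\ell$ be a real linear form with $\norm\ell_2=1$. Then $\norm{\ell^2}_t\le2t$. From $(\Im z)^2\le2|z|(|z|-\Re z)$ and the Cauchy--Schwarz inequality,
\[ \big|\E[\ell\Im r_\flat]\big|^2\le2\,\E\big[|r_\flat|\ell^2\big]\,\E\big[|r_\flat|-\Re r_\flat\big]\le C\mu^2/q.\qedhere \]
\end{proof}

\begin{lemma}[Bilinear estimate]\label{lem:bilinear}
Let $r\in\cN$ and $v\in L^p(\gamma)$ satisfy $qE_p(r)\le\kappa$ and $qE_p(v)\le\kappa$. For every integer $L\ge3$,
\[
\Re\E[v\,Tr]\le(p-1)\sqrt{E_p(r)E_p(v)}
+C\Big(w^{L-1}+3^L\kappa^{1/6}+\frac\mu{\sqrt\kappa}+\frac{\mu^2}\kappa\Big)\frac\kappa q .
\]
\end{lemma}

\begin{proof}
Introduce the norm $[g]$ given by $[g]^2=\E\,\cQ_p(g)=w^2\norm{\Re g}_2^2+\norm{\Im g}_2^2$. It satisfies $[g]^2=\sum_n[J_ng]^2$. By Lemma~\ref{lem:pointwise}(a),
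\begin{equation}\label{eq:sharpbounds}
[r_\sharp]^2\le27\kappa/q,\qquad\norm{r_\sharp}_2^2\le27\kappa,
\end{equation}
and the same holds for $v_\sharp$. The bilinear form $\cB(g_1,g_2)=\E[g_1\,TJ_{\ge2}g_2]$ is symmetric. Since $r\in\cN$, we have $\E[v\,Tr]=\cB(v,r)$. We expand this into four terms.

\smallskip
\emph{The mixed terms.} For $2\le t\le q$, factor $T=U_{1/\sqrt{t-1}}\,U_{-iw\sqrt{t-1}}$. By \eqref{eq:nelson},
\[ \norm{TJ_{\ge2}g}_t\le\frac{t-1}{q-1}\norm g_2\le\frac tq\norm g_2 . \]
So Lemma~\ref{lem:large}(ii) and \eqref{eq:sharpbounds} give
\[ |\cB(v_\flat,r_\sharp)|+|\cB(v_\sharp,r_\flat)|\le C\mu\sqrt\kappa/q . \]

\emph{Both factors large.} Put $A=\norm{r_\flat}_p$ and $\alpha=\E r_\flat$, and define $A',\alpha'$ in the same way from $v_\flat$. We have $TJ_{\ge2}=T-J_0+iwJ_1$. By \eqref{eq:T},
\[ \Re\cB(v_\flat,r_\flat)\le AA'-\Re(\alpha\alpha')+w\,\big|\Im\E[J_1v_\flat\cdot J_1r_\flat]\big|. \]
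The last term is at most $C\mu^2/q$ by Lemma~\ref{lem:large}(iii). For $|z|,|z'|\le1$, each of $1-\Re z\Re z'$ and $\Im z\Im z'$ is at most $(1-\Re z)+(1-\Re z')$. By scaling and Lemma~\ref{lem:large}(i),
\[ AA'-\Re(\alpha\alpha')\le2A'(A-\Re\alpha)+2A(A'-\Re\alpha')\le C\mu^2/q . \]

\emph{Both factors bounded.} Write $J_nr_\sharp=a_n+ib_n$ and $J_nv_\sharp=a_n'+ib_n'$ with $a_n,b_n,a_n',b_n'$ real. The contribution of degree $n\ge2$ to $\Re\cB(v_\sharp,r_\sharp)$ is
\[
\pm w^n\,\E[a_na_n'-b_nb_n']\quad(n\text{ even}),\qquad
\pm w^n\,\E[a_nb_n'+b_na_n']\quad(n\text{ odd}).
\]
Since $r\in\cN$, we have $a_2=-J_2\Re r_\flat$. Thus $w^2|\E[a_2a_2']|\le C\mu\sqrt\kappa/q$. Apart from this one term, the contribution of degree $n$ is at most $w^{\max(2,n-2)}[J_nr_\sharp][J_nv_\sharp]$. Therefore
\[
\Re\cB(v_\sharp,r_\sharp)\le w^2[J_{\le L}r_\sharp][J_{\le L}v_\sharp]+27w^{L-1}\kappa/q+C\mu\sqrt\kappa/q .
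\]

Let $\Omega=\{|r_\sharp|>\kappa^{1/6}\}$. Then $\gamma(\Omega)\le27\kappa^{2/3}$ by \eqref{eq:sharpbounds}. By \eqref{eq:poly} and H\"older's inequality, $\norm{J_{\le L}(g\one_\Omega)}_2\le3^{L/2}\gamma(\Omega)^{1/4}\norm g_2$. Apply this to the real and imaginary parts of $r_\sharp$, and apply Lemma~\ref{lem:pointwise}(a) off $\Omega$. The result is
\begin{align*}
[J_{\le L}r_\sharp]&\le(1+\kappa^{1/6})^{3/2}\sqrt{E_p(r)}+C\,3^{L/2}\kappa^{1/6}[r_\sharp]\\
&\le\sqrt{E_p(r)}+C\,3^{L/2}\kappa^{1/6}\sqrt{\kappa/q}.
\end{align*}
The same holds for $v$. Adding the four terms completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:away}]
We may assume that $E=E_p(r)>0$. Young's inequality for the product $(1+z)(1+\zeta)$ says that $2\Re(z\zeta)\le\Phi_p(z)+\Phi_q(\zeta)$, with equality when $1+z=\overline{(1+\zeta)}\,|1+\zeta|^{q-2}$. Hence
\[ E_q(Tr)=\max_{v\in L^p(\gamma)}\cK(v),\qquad\cK(v)=2\Re\E[v\,Tr]-E_p(v). \]
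Apply Lemma~\ref{lem:bilinear} with $\kappa=9qE$. Because $w^2\le p_1-1<1$, we can choose first $L$ and then $\kappa_1$, depending only on $p_1$ and $\eps$, so that
\[ \cK(v)\le2(p-1)\sqrt{E\,E_p(v)}-E_p(v)+\eps E\qquad\text{whenever }E_p(v)\le9E. \]
The right-hand side is at most $((p-1)^2+\eps)E$, and it is negative when $E_p(v)=9E$. If $E_p(v)>9E$, choose $\lambda\in(0,1)$ with $E_p(\lambda v)=9E$. Since $\cK$ is concave and $\cK(0)=0$, we get $\lambda\cK(v)\le\cK(\lambda v)<0$.
\end{proof}

\section{Exponents near $2$}\label{sec:near}

Throughout this section,
\[ \sigma=2-p=1-w^2,\qquad\beta=\frac2p-1=1-\frac2q\le\sigma,\qquad R=I-U_{w^2}. \]

\begin{proposition}\label{prop:near}
There are absolute constants $C$ and $\eta_0\in(0,\frac12]$ with the following property. If $0<\eta\le\eta_0$, $\ 0<\sigma\le\eta^2$, and $r\in\cN$ satisfies $\norm r_p\le\frac12\eta^2e^{-1/\eta}$, then
\[ E_q(Tr)\le(1-2\sigma+C\eta\sigma)E_p(r). \]
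\end{proposition}

We first prove a weighted estimate. After division by $\sigma$, its limit as $\sigma\to0$ is a form of Feissner's second order logarithmic Sobolev inequality \cite{feissner}.

\begin{lemma}[Relative boundedness]\label{lem:weighted}
Let $\sigma\le\frac14$, and let $V\ge0$ satisfy $\E e^V\le2$. For every $v\in L^2(\gamma)$ with $\E v=0$,
\[ \big\|(e^{\beta V/2}-e^{-\beta V/2})\,U_wv\big\|_2\le C\norm{Rv}_2 . \]
\end{lemma}

\begin{proof}
Pointwise,
\[
(e^{\beta V/2}-e^{-\beta V/2})^2\le e^{\beta V}\min(1,\sigma V)^2
=2\sigma^2\int_0^{1/\sigma}e^{\beta V}\one_{V>t}\;t\,dt .
\]
For each $t$, split $v$ at degree $t/8$. Since $\frac\beta2+\frac1q=\frac12$, H\"older's inequality and \eqref{eq:nelson} give
\[ \norm{e^{\beta V/2}U_wJ_{>t/8}v}_2\le(\E e^V)^{\beta/2}\norm{U_wJ_{>t/8}v}_q\le2\norm{J_{>t/8}v}_2 . \]
Since $2\beta\le\frac12$, we have $\E[e^{2\beta V}\one_{V>t}]\le2e^{-t/2}$. So by H\"older's inequality and \eqref{eq:poly},
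\[ \norm{e^{\beta V/2}\one_{V>t}\,U_wJ_{\le t/8}v}_2\le(2e^{-t/2})^{1/4}\,3^{t/16}\norm v_2\le2e^{-t/20}\norm v_2 . \]
The square of the norm to be estimated is thus at most
\[
C\sigma^2\int_0^{1/\sigma}\big(\norm{J_{>t/8}v}_2^2+e^{-t/10}\norm v_2^2\big)\,t\,dt
\le C\sum_{n\ge1}\min(1,\sigma n)^2\norm{J_nv}_2^2 .
\]
The eigenvalue of $R$ in degree $n$ is $1-(1-\sigma)^n\ge\frac12\min(1,\sigma n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
Let $h=Tr$. We now split at height $\eta$, writing $r_\sharp=r\one_{|r|\le\eta}$ and $h_\sharp=h\one_{|h|\le\eta}$, with $r_\flat=r-r_\sharp$ and $h_\flat=h-h_\sharp$.

\smallskip
\emph{Step 1: a nonnegative form.} Let $\lambda=e^{1/\eta}$, and define
\[
V_1=p\log\big(\lambda(1+|r|)\big)\one_{|r|>\eta},\qquad
V_2=q\log\big(\lambda(1+|h|)\big)\one_{|h|>\eta}.
\]
Put $a=e^{-\beta V_1}\le1$ and $b=e^{\beta V_2}\ge1$. For $x>\eta$ we have $1+x\le2x/\eta$. Since $\norm h_q\le\norm r_p\le\eta^2/(2\lambda)$, it follows that $\E e^{V_j}\le1+\eta$ for $j=1,2$. By H\"older's inequality,
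\begin{equation}\label{eq:weights}
\norm g_p^2\le(1+\eta)^\beta\,\E[a|g|^2],\qquad\E[b|g|^2]\le(1+\eta)^\beta\norm g_q^2 .
\end{equation}
Let $M=1+2\sigma\eta\ge(1+\eta)^{2\beta}$. By \eqref{eq:weights} and \eqref{eq:T}, the Hermitian form
\[ \cH(g_1,g_2)=M\,\E[a\,g_1\overline{g_2}]-\E[b\,Tg_1\overline{Tg_2}] \]
is well defined and nonnegative on $L^2(a\,d\gamma)$. This space contains $r$ and all of $L^2(\gamma)$. Set
\[ S=\E[a|r|^2],\qquad Y=\E[a|r_\flat|^2]+\E[b|h_\flat|^2]. \]
Then $\E[b|h|^2]\le MS$ and $Y\le3S$.

\smallskip
\emph{Step 2: comparison with $E_p$ and $E_q$.} Let $\eta_0$ be small, and recall that $\sigma\le\eta^2$ and $q-2=\sigma/(1-\sigma)$. By Lemma~\ref{lem:pointwise}(b),
\begin{align*}
\Phi_p(r)&\ge(1-\sigma)e^{\sigma/\eta}a|r|^2\ge\Big(1+\frac\sigma{2\eta}\Big)a|r|^2&&\text{where }|r|>\eta,\\
\Phi_q(h)&\le(q-1)e^{-(q-2)/\eta}b|h|^2\le\Big(1-\frac\sigma{2\eta}\Big)b|h|^2&&\text{where }|h|>\eta.
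\end{align*}
On the complementary sets the weights equal $1$. There we use Lemma~\ref{lem:pointwise}(c) and the identity $\cQ_s(z)=|z|^2+(s-2)(\Re z)^2$. Integration gives
\begin{align*}
E_p(r)&\ge S-\sigma\norm{\Re r_\sharp}_2^2+\frac\sigma{2\eta}\E[a|r_\flat|^2]-C\sigma\eta S,\\
E_q(h)&\le\E[b|h|^2]+\sigma\norm{\Re h_\sharp}_2^2-\frac\sigma{2\eta}\E[b|h_\flat|^2]+C\sigma\eta S .
\end{align*}
In particular $E_q(h)\le(1+C\sigma)S$, and
\begin{equation}\label{eq:step2}
E_p(r)-E_q(h)\ge\cH(r,r)-\sigma\big(\norm{\Re r_\sharp}_2^2+\norm{\Re h}_2^2\big)+\frac\sigma{2\eta}Y-C\sigma\eta S .
\end{equation}

\emph{Step 3: orthogonality.} Let $\rho=r_\sharp-\Pi r_\sharp=r_\sharp+\Pi r_\flat$. Then $\rho\in\cN$ and $\norm\rho_2^2\le\norm{r_\sharp}_2^2\le S$. By \eqref{eq:weights}, $\norm{r_\flat}_p\le C\sqrt Y$. Since $p\ge\frac43$, \eqref{eq:poly} gives $\norm{\Pi r_\flat}_2\le C\sqrt Y$. Also $\norm{Tr_\flat}_2\le C\sqrt Y$ by \eqref{eq:T}, and $\norm{ar_\flat}_2\le\sqrt Y$. Hence
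\begin{equation}\label{eq:rho}
\norm{r_\sharp-\rho}_2+\norm{ar-\rho}_2+\norm{h-T\rho}_2\le C\sqrt Y,
\qquad\norm\rho_2^2\ge S-C\sqrt{SY}.
\end{equation}
Write $n^*=\min(n,4)$. For $n\ge2$,
\[ \norm{\Re J_n\rho}_2^2+\norm{\Re TJ_n\rho}_2^2\le(n^*-2)\norm{J_n\rho}_2^2 . \]
Indeed, $J_2\rho$ and $TJ_2\rho$ are purely imaginary, $\Re TJ_3\rho=-w^3\Im J_3\rho$, and for $n\ge4$ the bound is trivial. Therefore
\begin{equation}\label{eq:step3}
\norm{\Re r_\sharp}_2^2+\norm{\Re h}_2^2\le\sum_{n\ge2}(n^*-2)\norm{J_n\rho}_2^2+C\sqrt{SY}.
\end{equation}

\emph{Step 4: a lower bound for $\cH(r,r)$.} Define
\[
v=\sum_{n\ge2}\frac{1-w^{2n^*}}{1-w^{2n}}J_n\rho,\qquad
\Sigma=\E[\rho\,\overline{Rv}]=\sum_{n\ge2}(1-w^{2n^*})\norm{J_n\rho}_2^2 .
\]
The multipliers defining $v$ lie in $(0,1]$. Thus $\norm v_2\le\sqrt S$ and $\E[v\overline{Rv}]\le\Sigma$. Moreover $\norm{Rv}_2\le4\sigma\sqrt S$. Since $a\le1\le b$,
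\[ \cH(v,v)\le M\norm v_2^2-\norm{Tv}_2^2\le\Sigma+2\sigma\eta S . \]
The identity $\E[Tg\,\overline{Tv}]=\E[g\,\overline{U_{w^2}v}]$ holds for $g\in L^2$. It extends to $g\in L^p$ because $U_{w^2}v\in L^q$. Consequently
\[
\cH(r,v)=(M-1)\E[ar\overline v]+\E[ar\,\overline{Rv}]
-\E[(1-a)r\,\overline{U_{w^2}v}]-\E[(b-1)h\,\overline{Tv}].
\]
The first term has modulus at most $2\sigma\eta S$. By \eqref{eq:rho}, the second differs from $\Sigma$ by at most $C\sigma\sqrt{SY}$. For the last two, write
\[ (1-a)r=(a^{-1/2}-a^{1/2})\,a^{1/2}r_\flat,\qquad(b-1)h=(b^{1/2}-b^{-1/2})\,b^{1/2}h_\flat . \]
Use the Cauchy--Schwarz inequality, and apply Lemma~\ref{lem:weighted} to the pairs $(V_1,U_wv)$ and $(V_2,U_{-i}v)$. Each of these two terms then has modulus at most $C\sqrt Y\norm{Rv}_2\le C\sigma\sqrt{SY}$.

Now $\cH(r-v,r-v)\ge0$, and $1-w^{2n^*}\ge n^*\sigma-6\sigma^2$. It follows that
\begin{equation}\label{eq:step4}
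\cH(r,r)\ge2\Re\cH(r,v)-\cH(v,v)\ge\sigma\sum_{n\ge2}n^*\norm{J_n\rho}_2^2-C\sigma\sqrt{SY}-C\sigma\eta S .
\end{equation}

\emph{Step 5: absorption.} Combining \eqref{eq:step2}--\eqref{eq:step4}, we obtain
\[ E_p(r)-E_q(h)\ge\sigma\Big(2S-C\sqrt{SY}+\frac Y{2\eta}-C\eta S\Big)\ge\sigma(2-C\eta)S . \]
The last step uses $C\sqrt{SY}\le Y/(2\eta)+\frac12C^2\eta S$. Since $S\ge(1-C\sigma)E_q(h)$ and $\sigma\le\eta^2$, we conclude that $E_p(r)\ge(1+2\sigma-C\eta\sigma)E_q(h)$. This implies the proposition.
\end{proof}

\section{Conclusion of the proofs}\label{sec:conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Choose $\eta\le\eta_0$ with $C\eta\le\eps$, where $C$ is the constant in Proposition~\ref{prop:near}. Suppose first that $2-p\le\eta^2$. If $E_p(r)\le1$, then \eqref{eq:convexity} and \eqref{eq:Enorm} give $\norm r_p^2\le CE_p(r)$. So Proposition~\ref{prop:near} applies once $\kappa_0$ is small in terms of $\eta$. It gives the result, because $1-2\sigma\le(p-1)^2$. If instead $2-p>\eta^2$, apply Proposition~\ref{prop:away} with $p_1=2-\eta^2$ and with $\eps\eta^2$ in place of $\eps$.
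\end{proof}

\begin{proof}[Proof of \eqref{eq:refined}]
The upper bound is in Lemma~\ref{lem:normal}. Let $\kappa_0$ correspond to $\eps/2$ in Proposition~\ref{prop:local}, and set $\kappa=\min(\eps,\kappa_0/12)$. Write $\Gamma=\Gamma_p(f)$ and $\delta=\delta_p(f)$.

Suppose first that $\Gamma\le\kappa/q$, so that $\Gamma\le\eps/2$. Let $r$ be given by Lemma~\ref{lem:normal}. Then
\[ \tfrac p2E_p(r)=(1-\Gamma)^{-p}-1\le6\Gamma, \]
so $qE_p(r)\le\kappa_0$. Therefore $E_q(Tr)\le(1-\theta)E_p(r)$, where $\theta=(1-\frac\eps2)p(2-p)$. By \eqref{eq:Enorm} and the concavity of $x\mapsto x^{p/q}$,
\[ \norm{1+Tr}_q^p\le1+\tfrac p2E_q(Tr)\le\theta+(1-\theta)\norm{1+r}_p^p . \]
Dividing by $\norm{1+r}_p^p$ gives
\[ p\delta\ge1-(1-\delta)^p\ge\theta\big(1-(1-\Gamma)^p\big)\ge\theta p\,\Gamma(1-\Gamma). \]
Hence $\delta\ge(1-\eps)p(2-p)\Gamma$.

This applies in particular to every function with $\Gamma_p=\kappa/q$. Proposition~\ref{prop:reduction}, with $\vartheta=\kappa/q$, now gives $\delta\ge(1-\eps)p(2-p)\kappa/q$ whenever $\Gamma\ge\kappa/q$.
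\end{proof}

Since $\dist_p(f,\fG)\le\norm f_p$, inequality \eqref{eq:main} follows from \eqref{eq:refineddist} with $\eps=\frac12$ and $c=\kappa/4$. Of Theorems~\ref{thm:main} and~\ref{thm:refined}, only the optimality assertions remain.

\section{Sharpness of the constants}\label{sec:sharp}

Fix $p$ and $d$. In this section the terms $o(\cdot)$ and $O(\cdot)$ may depend on them. Let $\psi(y)=y_1^3-3y_1$, and let $F_t$ correspond to $u_t=1+t\psi$ under \eqref{eq:transfer}, where $t\to0^+$. We have $\E\psi^2=6$ and $T\psi=iw^3\psi$. For any polynomial $g$, dominated convergence gives $t^{-2}E_s(tg)\to\E\,\cQ_s(g)$. Thus
\[ \norm{u_t}_p=1+3(p-1)t^2+o(t^2),\qquad\norm{Tu_t}_q=1+3(p-1)^3t^2+o(t^2), \]
and
\begin{equation}\label{eq:example}
\delta_p(F_t)=3p(p-1)(2-p)t^2+o(t^2).
\end{equation}

By Lemma~\ref{lem:escape} and the case of equality in H\"older's inequality, a Gaussian attaining $\Lambda_p(F_t)$ is a multiple of $G_{P_t}$, where $P_t\in\cP$, $\E P_t=0$, and $P_t\to0$. Since $\psi$ is orthogonal to all polynomials of degree at most $2$, for small $P\in\cP$ with $\E P=0$ we have
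\[ \log\frac{|\E[u_te^P]|}{\norm{e^P}_q}=-\tfrac12\E\,\cQ_q(P)+O\big((t+\norm P_2)\norm P_2^2\big). \]
By \eqref{eq:testing}, this forces $P_t=0$ for small $t$. So $\Gamma_p(F_t)=1-\norm{u_t}_p^{-1}=3(p-1)t^2+o(t^2)$, and $\delta_p(F_t)/\Gamma_p(F_t)\to p(2-p)$. This completes the proof of Theorem~\ref{thm:refined}.

Next choose a Gaussian whose distance from $F_t$ is within $t^2$ of the infimum. It converges to $F_0$. By Lemma~\ref{lem:escape}, it corresponds under \eqref{eq:transfer} to $e^{P_t}$ for some new $P_t\in\cP$ tending to $0$. Since $\norm{e^{P_t}-1}_p=O(t)$ and $\cP$ has finite dimension, $P_t=O(t)$. Hence
\begin{equation}\label{eq:tangent}
\norm{u_t-e^{P_t}}_p=\norm{t\psi-P_t}_p+O(t^2).
\end{equation}
For polynomials $g$ of degree at most $3$, the inequality $\norm g_2\le\norm g_1^{1/3}\norm g_4^{2/3}$ and \eqref{eq:poly} give $\norm g_2\le27\norm g_1$. Also $\norm{t\psi-P_t}_2\ge\sqrt6\,t$. Therefore
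\[ \frac{\dist_p(F_t,\fG)}{\norm{F_t}_p}\ge\frac{\sqrt6}{27}\,t-O(t^2). \]
Comparison with \eqref{eq:example} shows that \eqref{eq:main} requires $c\le\frac p2\,3^6<3^6$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Application to the entropic uncertainty inequality}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Assume first that $f\in L^1\cap L^2$, so that $\widehat f\in L^2\cap L^\infty$. By monotone convergence of difference quotients, $\int|f|^p$ and $\int|\widehat f|^q$ have the expected one-sided derivatives at $p=q=2$. Also $\log\bA_p=-\frac14(2-p)\log(e/2)+o(2-p)$. It follows that
\[ \lim_{p\to2^-}\frac{\delta_p(f)}{2-p}=\tfrac14\cE(f). \]

A Gaussian with $\norm G_q=1$ satisfies $\norm G_2^2=(q/2)^{d/2}\norm G_\infty^{2-q}$. Let $m>0$. Considering separately the cases $\norm G_\infty\le m$ and $\norm G_\infty>m$, we find
\[ \Lambda_p(f)\le\max\big(m\norm f_1,\ (q/2)^{d/4}m^{1-q/2}\Lambda_2(f)\big). \]
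Letting $p\to2$ and then $m\to0$ gives $\limsup\Lambda_p(f)\le\Lambda_2(f)$. Since $\dist_2(f,\fG)^2=1-\Lambda_2(f)^2$,
\[ \liminf_{p\to2^-}\Gamma_p(f)\ge1-\Lambda_2(f)\ge\tfrac12\dist_2(f,\fG)^2 . \]
Dividing \eqref{eq:refined} by $2-p$ and passing to the limit proves the inequality for such $f$.

For general $f$, let $f_n(x)=f(x)e^{-\pi|x|^2/n^2}$. Then $f_n\in L^1\cap L^2$ and $f_n\to f$ in $L^2$. Moreover $\widehat{f_n}=\widehat f*k_n$, where the $k_n$ are probability densities forming an approximate identity. The function
\[ \Psi(x)=\int_0^x(x-t)(1+|\log t|)\,dt \]
is convex, increasing, and comparable to $x^2(1+|\log x|)$. We have $\Psi(|f_n|)\le\Psi(|f|)\in L^1$. By Jensen's inequality, $\Psi(|\widehat{f_n}|)\le\Psi(|\widehat f|)*k_n$, and the right-hand side converges in $L^1$. By the generalized dominated convergence theorem, the entropy integrals of $f_n$ and $\widehat{f_n}$ converge along a subsequence to those of $f$ and $\widehat f$. The inequality for $f$ therefore follows from that for $f_n/\norm{f_n}_2$.

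For optimality take $f(x)=2^{d/4}e^{-\pi|x|^2-i\pi tx_1^2}$. Direct calculation gives $\cE(f)=\frac12\log(1+t^2)$. With $p=2$ in \eqref{eq:transfer}, $f$ corresponds to a multiple of $e^{-ity_1^2/4}$. The argument leading to \eqref{eq:tangent} gives
\[ \dist_2(f,\fG)=\tfrac t4\norm{y_1^2-1}_2+O(t^2)=\frac t{\sqrt8}+O(t^2). \]
Thus $\cE(f)/\dist_2(f,\fG)^2\to4$ as $t\to0^+$.
\end{proof}

\section{A remark}\label{sec:remark}

In the June 2014 version of \cite{christ}, the coefficient $\frac12(p-1)(2-p)\bA_p^d$ in Theorem 1.3 is asserted to be optimal, on the basis of a truncated form of the cubic perturbation used in \S\ref{sec:sharp}. Formula \eqref{eq:example} gives $p$ times that value. The reason is that a real odd perturbation has a purely imaginary Fourier transform. It therefore enters $\cQ_q$ with coefficient $1$, whereas the upper bound for the second variation in \cite{christ} assigns the coefficient $q-1$ to real and imaginary parts alike. This does not affect the inequalities proved there. Keeping the two parts separate is what produces the factor $p(2-p)$ in Theorem~\ref{thm:refined}.

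\end{document}
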